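\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\Sha}{\mathrm{Sha}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\red}{red}
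\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\can}{can}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}

\begin{document}

\title{An Exact Formula for the Manin Constant\\
of Elliptic Curves over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve over a global function field with
constant field $\FF_q$. We prove that the values of the normalised newform of
$E$ generate the group $q^{-h}\ZZ$, where $h$ is the smallest geometric genus of
an elliptic surface in the isogeny class of $E$. This determines the Manin
constant of $E$, for which P\'al had obtained an upper bound under a hypothesis
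on the class number. We deduce the degree conjecture for Drinfeld modular
parametrisations, for every function field and every conductor.

\medskip\noindent
2020 Mathematics Subject Classification: 11G05 (Primary) 11G40, 11G09, 11R58,
14F30 (Secondary)

\noindent
Keywords and Phrases: Manin constant; modular degree; function field; Gauss sum;
equivariant Euler characteristic.
\end{abstract}

\section*{Introduction}

An elliptic curve over a global field carries two integral structures, one coming
from its newform and one from its N\'eron model. The Manin constant measures the
discrepancy between them. Over $\QQ$ it is the subject of conjectures of Manin
and Stevens, see \cite{St}. The purpose of this paper is to compute it over
global function fields.

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over
$\FF_q$, where $q=p^f$, and let $K$ be its function field. Let $E$ be a
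non-isotrivial elliptic curve over $K$, with conductor $N$ and minimal
discriminant $\Delta_E$. No restriction is placed on $p$ or on the reduction
of~$E$. Two numbers will be compared.

The first is automorphic. Let $\varphi$ be the newform on $\GL_2(\Ad_K)$ attached
to $E$, normalised by its first Fourier coefficient (see (\ref{Fourier})). Its
values generate a subgroup of $\QQ$ of the form $p^{-m(E)}\ZZ$. Following P\'al
\cite{Pa}, we call $m(E)$ the \emph{Manin constant} of $E$. It depends only on
the isogeny class of $E$.

The second is geometric. Let $\cE\to C$ be the minimal regular model of $E$ and
put
\[h(E):=\frac{\deg\Delta_E}{12}+g-1=\dim_{\FF_q}H^2(\cE,\cO_\cE).\]
This number varies in the isogeny class. Every class contains a curve whose
$j$-invariant is not a $p$th power in $K$, and we call such a curve
\emph{Frobenius-minimal}.

P\'al \cite[Theorem~1.3]{Pa} proved that $m(E)\le f\,h(E)$ if $p$ does not divide
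the class number $|\Pic^0(C)(\FF_q)|$, and he gave examples in which equality
holds. To our knowledge, neither the bound without this hypothesis nor a general
lower bound has been available. Our main result, proved in
Section~\ref{MainSection}, supplies both.

\begin{thm*}[Manin constant formula]
Let $E_0$ be a Frobenius-minimal curve isogenous to $E$. Then the values of
$\varphi$ generate the group $q^{-h(E_0)}\ZZ$. Equivalently,
\[m(E)=f\cdot\Bigl(\frac{\deg\Delta_{E_0}}{12}+g-1\Bigr).\]
Moreover, $h(E_0)$ is the minimum of $h$ on the isogeny class of $E$.
\end{thm*}

So, as in Stevens' conjecture, the newform singles out the curves of least
height. In particular, $\varphi$ is integer-valued if and only if $E$ is
isogenous to the generic fibre of a geometrically rational elliptic surface.

The main application concerns modular parametrisations. Suppose that $E$ has
split multiplicative reduction at a place $\infty$ and write $N=\fn\infty$. Let
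$E^{\mathrm{opt}}$ be the strong Weil curve in the isogeny class of $E$, and let
$\delta$ be the degree of its parametrisation by the Drinfeld modular curve
$X_0(\fn)$. The analogue of Frey's degree conjecture predicts that
$\delta\ll_\varepsilon|N|^{2+\varepsilon}$, where $|D|:=q^{\deg D}$. Papikian
\cite{Pp} obtained a bound of this kind under an assumption similar to Manin's
conjecture. P\'al \cite{Pa} proved the conjecture when $N$ is square-free and $p$
does not divide the class number. In Section~\ref{DegreeSection} we remove both
conditions and determine the order of magnitude.

\begin{thm*}[Degree formula]
With implied constants depending only on $K$ and $\infty$, we have
\[\delta\cdot\bigl(-\ord_\infty j(E^{\mathrm{opt}})\bigr)
=|N|\cdot|\Delta_{E_0}|^{1/6}\cdot\bigl(\log(2+\deg N)\bigr)^{O(1)}.\]
In particular, $\delta\le|N|^2\,(\log(2+\deg N))^{O(1)}$.
\end{thm*}

Here is an outline of the proof of the first theorem. As in \cite{Ta1} and
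\cite{Pa}, the values of $\varphi$ are related by Fourier inversion to products
of Gauss sums and twisted L-functions of $E$. We set this up in
Section~\ref{BirchSection}. An estimate made one character at a time loses the
$p$-part $\Gamma$ of the class group in the inversion. We therefore keep $\Gamma$
in the coefficients and consider L-functions $L(E,\rho,T)$ and $L(\rho,T)$ with
coefficients in a group ring $\cO[\Gamma]$, where $\rho$ is a tame character. In
Section~\ref{EulerSection} we prove the following statement over a localisation
$R$ of a polynomial ring over $\cO[\Gamma]$.

\begin{thm*}[Euler characteristic formula]
Up to a unit,
\[q^{\deg\Delta_E/12}\;\frac{L(E,\rho,T/q)}{L(\rho,T/q)}\]
is the determinant of a square matrix over $R$, which represents a syntomic
complex of a cover of $\cE$.
\end{thm*}

The power of $q$ arises as an equivariant Euler characteristic of the structure
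sheaf. The Gauss sum of $\rho$ is absorbed by the denominator $L(\rho,T/q)$, and
the upper bound for $m(E)$ follows.

For the lower bound we need a twist whose valuation is almost as small as the
upper bound allows. In Section~\ref{SelmerSection} we construct a wildly ramified
cyclic tower in which the size $r$ of the above matrix does not grow. Its branch
points are chosen so that they detect a Selmer group and so that the extension
class of $E[p]$ is not a local norm there. The second requirement is where
Frobenius-minimality enters. A character of order $p^n$ of this tower then gives
$f\,h(E_0)-m(E)\le r/(p^n-p^{n-1})$, and we let $n$ grow.

Several of the tools have precedents. The comparison of $p$-adic valuations of
epsilon constants with equivariant coherent Euler characteristics is due to
Chinburg \cite{Ch} for tame covers and to Fischbacher-Weitz and K\"ock \cite{FK}
for weakly ramified covers of curves; Section~\ref{EulerSection} applies this
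technique to the twists of $E$. Equivariant complexes of a similar kind are used
in \cite{BKK}. For the trivial group, our determinant formula is a form of
results of Milne \cite{Mi1} and of Lai, Longhi, Suzuki, Tan and Trihan
\cite{LLSTT}. For curves that are semistable everywhere, Tan \cite{Ta2} has
recently proved that the $p$-adic L-functions of $\ZZ_p^d$-extensions are
integral in the normalisation given by $q^{h(E)}$. The extension class of $E[p]$
is the basis of the $p$-descents of Voloch \cite{Vo} and Ulmer \cite{Ul1}, and
cutting down Selmer groups by auxiliary places is a method of Kolyvagin and of
Mazur and Rubin \cite{MR}.

\medskip\noindent
\textbf{Notations.} We fix embeddings of $\bar\QQ$ into $\mathbb C$ and
$\bar\QQ_p$. The valuation $v$ on $\bar\QQ_p$ satisfies $v(p)=1$. We extend it to
rational functions by assigning to a polynomial the least valuation of a
coefficient. For $x\in\FF_p$ we put $\ee(x):=\exp(2\pi i x/p)$. The letter
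$\omega$ denotes the Hodge bundle of $\cE\to C$; it has degree
$\deg\Delta_E/12$, and its inverse is the first higher direct image of $\cO_\cE$.
The integers $a(D)$ are defined by the Euler product
$L(E,T)=\sum_{D\ge0}a(D)T^{\deg D}$, and $a(D)=0$ if $D$ is not effective.
Cohomology of group schemes is flat cohomology. For standard facts on elliptic
curves over $K$ we refer to \cite{Ul2}.

\section{A Variant of Birch's Formula}\label{BirchSection}

In this section we write the values of $\varphi$ as sums over linear systems and
relate them to twisted L-functions. Proposition~\ref{wild} will be used for the
lower bound on $m(E)$ and Proposition~\ref{rankone} for the upper bound.

Let $\Psi$ be a non-trivial character of $\Ad_K/K$ and let $\fd$ be the
associated canonical divisor. The newform $\varphi$ is the cusp form with trivial
central character, right invariant under the Hecke congruence subgroup $K_0(N)$,
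such that
\begin{equation}\label{Fourier}
\varphi\begin{pmatrix}y&x\\0&1\end{pmatrix}
=\sum_{\eta\in K^\times}\frac{a(\fd+\dv(\eta y))}{|\fd+\dv(\eta y)|}\,\Psi(\eta x),
\end{equation}
see \cite{We} and \cite[\S9]{De1}. For a line bundle $\cL$ on $C$ and an
$\FF_p$-linear map $\xi:H^0(C,\cL)\to\FF_p$ we put
\[\varphi(\cL,\xi):=q^{-\deg\cL}\sum_{0\ne\eta\in H^0(C,\cL)}a(\dv\eta)\,\ee(\xi(\eta)).\]

\begin{lem}\label{values}
The values of $\varphi$ are exactly the numbers $\varphi(\cL,\xi)$. They generate
the group $p^{-m(E)}\ZZ$ for some integer $m(E)\ge0$.
\end{lem}

\begin{proof}
Let $B$ be the upper triangular subgroup. Weak approximation on $\PP^1$ at the
places dividing $N$ gives $\GL_2(\Ad_K)=\GL_2(K)B(\Ad_K)K_0(N)$. So every value
is of the form (\ref{Fourier}). There $\eta$ runs through the non-zero sections
of $\cL=\cO(\fd+\dv y)$, and every character of $H^0(C,\cL)$ is of the form
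$\eta\mapsto\Psi(\eta x)$. This proves the first claim.

Rescaling $\eta$ by $\FF_p^\times$ shows that $\varphi(\cL,\xi)\in\ZZ[1/p]$. There
are finitely many values, because $\varphi$ has compact support modulo
$\GL_2(K)$ and the centre. Finally $\varphi(\cO_C,\xi)=-1$ for $\xi\ne0$.
\end{proof}

Let $M\ne0$ be an effective divisor. The ray class group $\Pic_M$ consists of the
classes of pairs $(\cL,t)$, where $t:\cL|_M\to\cO_M$ is an isomorphism. An
effective divisor $D$ disjoint from $M$ has the class $[D]$ of $\cO(D)$ with its
canonical trivialisation. We define $\iota:\cO_M^\times\to\Pic_M$ by
$\iota(s)\cdot(\cL,t)=(\cL,st)$. For an $\FF_p$-linear map
$\lambda:\cO_M\to\FF_p$ we have the universal Gauss sum
\[\tau:=\sum_{s\in\cO_M^\times}\ee(\lambda(s))\,\iota(s).\]
The pairs $(s,D)$ with $\iota(s)[D]=(\cL,t)$ correspond bijectively to the
sections $\eta\in H^0(C,\cL)$ for which $t(\eta)$ is a unit, via
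$(s,D)=(t(\eta),\dv\eta)$. Hence, for any function $b$ on effective divisors,
\begin{equation}\label{Birch}
\tau\cdot\sum_{D\cap M=\emptyset}b(D)[D]
=\sum_{(\cL,t)\in\Pic_M}\Bigl(\sum_{t(\eta)\in\cO_M^\times}
b(\dv\eta)\,\ee(\lambda(t(\eta)))\Bigr)\,(\cL,t).
\end{equation}

\begin{prop}\label{wild}
Let $\chi$ be a ray class character of $p$-power order whose conductor $M$ is
non-zero and disjoint from $N$. Then
\[v\bigl(L(E,\chi,T/q)\bigr)+\tfrac12 f\deg M\;\ge\;-m(E).\]
\end{prop}

\begin{proof}
Choose $\lambda$ so that its kernel contains no non-zero ideal. As
$\chi\circ\iota$ is primitive, we have $|\chi(\tau)|^2=|M|$, and
$\sum_s\chi(\iota(s))\ee(\lambda(sy))=0$ for every non-unit $y\in\cO_M$. We apply
$\chi$ to (\ref{Birch}) with $b(D)=a(D)(T/q)^{\deg D}$. By the vanishing just
mentioned, the condition on $t(\eta)$ may be dropped, so
\[\chi(\tau)\,L(E,\chi,T/q)=\sum_{(\cL,t)}\chi(\cL,t)\,
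\varphi(\cL,\lambda\circ t)\,T^{\deg\cL}.\]
The right-hand side has valuation at least $-m(E)$. The number $\chi(\tau)$ lies
in a field $\QQ(\zeta_{p^n})$, which has only one prime above $p$. It therefore
has the same valuation as its complex conjugate, namely $\frac12f\deg M$.
\end{proof}

We next introduce L-functions with coefficients in a group ring. Let $X\to C$ be
a Galois cover of smooth projective geometrically connected curves over $\FF_q$
with abelian group $G=G'\times\Gamma$, where $\Gamma$ is the Sylow $p$-subgroup.
We assume:
\begin{itemize}
\item[$(*)$] the cover is tamely ramified, and it is unramified at the places
dividing $N$.
\end{itemize}
All inertia groups then lie in $G'$. Let $\cO$ be the ring of integers of a finite
extension of $\QQ_p$, with residue field $\FF$, and let $\rho:G'\to\cO^\times$ be
a character. We write $\rho$ also for the induced ring homomorphism
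$\cO[G]\to\cO[\Gamma]$, and $\rho(D)$ for the image of the Artin symbol of $D$.
Let
\[L(\rho,T):=\sum_D\rho(D)T^{\deg D},\qquad
L(E,\rho,T):=\sum_Da(D)\rho(D)T^{\deg D},\]
where $D$ runs through the effective divisors that avoid the places at which
$\rho$ is ramified. Every character of $\Gamma$ specialises these series to
complete L-functions. Hence $(1-T)(1-qT)L(\rho,T)$ and $L(E,\rho,T)$ are
polynomials over $\cO[\Gamma]$ with constant term $1$.

Let $u$ be a variable with $u^f=T$, and let $R$ be the localisation of
$\cO[\Gamma][u]$ at the prime ideal generated by the maximal ideal of
$\cO[\Gamma]$. It is a reduced local ring of dimension one with residue field
$\FF(u)$, and $R[1/p]$ is a product of fields. A polynomial over $\cO[\Gamma]$
with a unit coefficient is a unit in $R$; in particular
\begin{equation}\label{unit}
L(\rho,T)\in R^\times.
\end{equation}
Such a polynomial is not a zero divisor modulo any power of $p$. Therefore
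\begin{equation}\label{Gauss}
R\cap\cO[\Gamma][1/p][u]=\cO[\Gamma][u].
\end{equation}

The case that we need is the following. Let $M=P$ be a place not dividing $N$ and
let $\lambda$ be the trace of its residue field over $\FF_p$. Choose a class
$c_1\in\Pic_P$ of degree one, so that $\Pic_P=G\times\langle c_1\rangle$ with $G$
the subgroup of degree zero. Class field theory provides a cover $X_P\to C$ with
group $G=\Pic_P/\langle c_1\rangle$. It is ramified at most at $P$, with inertia
group the image of $\iota$, so it satisfies $(*)$.

\begin{prop}\label{rankone}
For the cover $X_P\to C$, and with $\zeta_p\in\cO$, we have
\[\rho(\tau)\,L(\rho,T/q)\in q^{1-g}R.\]
\end{prop}

\begin{proof}
Suppose that $\rho$ is ramified at $P$, so that $L(\rho,T)$ is a polynomial. For
$b(D)=q^{-\deg D}$, the coefficient of $(\cL,t)$ in (\ref{Birch}) is
\[q^{-\deg\cL}\sum_{\eta\in H^0(C,\cL)}\ee(\lambda(t(\eta)))
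\;-\;q^{h^0(\cL(-P))-\deg\cL}.\]
The second term does not depend on $t$, so it disappears on applying $\rho$. The
first term is $0$ or $q^{h^0(\cL)-\deg\cL}$, and it lies in $q^{1-g}\ZZ$ by
Riemann--Roch.

If $\rho$ is unramified, then $\rho(\tau)=-1$ and
\[(q-1)L(\rho,T/q)=\sum_{\deg\cL\ge0}\bigl(q^{h^0(\cL)}-1\bigr)\rho(\cL)(T/q)^{\deg\cL}
=q^{1-g}\frac{A(T)}{1-T}-\frac{qA'}{q-T}\]
with $A(T)\in\cO[\Gamma][T]$ and $A'\in\cO[\Gamma]$, again by Riemann--Roch. Both
terms lie in $q^{1-g}R$.
\end{proof}

\section{Computing Equivariant Euler Characteristics}\label{EulerSection}

The aim of this section is Theorem~\ref{EulerFormula}, which expresses a quotient
of the L-functions above as a determinant over $R$. In
Proposition~\ref{invariants} we interpret it, for the trivial cover, in terms of
Selmer groups.

Let $S$ be a smooth projective surface over $\FF_q$. We regard it as a scheme over
$\FF_p$, so that $R\Gamma(S,W\Omega^\bullet)$ is its crystalline cohomology, a
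perfect complex over $\ZZ_p$ with a linear Frobenius $\Fr$, see \cite{Il}. The
subcomplex
\[\cN:=\bigl(VW\cO\to W\Omega^1\to W\Omega^2\bigr)\]
of $W\Omega^\bullet$ has quotient $\cO_S$. There are two maps
$\cN\to W\Omega^\bullet$, the inclusion $\can$ and the divided Frobenius
$\Fr_1=(V^{-1},F,pF)$, and $p\Fr_1=\Fr\circ\can$. We define the perfect complex
\[\cK(S):=\mathrm{Cone}\Bigl(\can-u\Fr_1:\;R\Gamma(S,\cN)[u]\to
R\Gamma(S,W\Omega^\bullet)[u]\Bigr)[-1]\]
over $\ZZ_p[u]$; here $[u]$ means $\otimes_{\ZZ_p}\ZZ_p[u]$.

For a prime $\ell\nmid pf$, a superscript $(\ell)$ denotes base change from
$\FF_q$ to $\FF_{q^\ell}$, or equivalently from $\FF_p$ to $\FF_{p^\ell}$. Let
$\Sigma$ be the Galois group of this extension. We identify $\ZZ_p[\Sigma]$ with
$\ZZ_p[u]/(u^\ell-1)$, where $u$ is the Frobenius of $\FF_{p^\ell}/\FF_p$. This
ring is the product of $\ZZ_p$ and
\[A_\ell:=\ZZ_p[u]/(\Phi_\ell),\qquad \Phi_\ell=1+u+\dots+u^{\ell-1},\]
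and $A_\ell$ is a product of unramified discrete valuation rings. Every
$\ZZ_p[\Sigma]$-module $Y$ splits accordingly as $Y^\Sigma\oplus Y^\new$.

\begin{lem}\label{special}
\begin{itemize}
\item[(a)] We have
$R\Gamma(S^{(\ell)},\ZZ_p(1))\cong\cK(S)\otimes^L_{\ZZ_p[u]}\ZZ_p[\Sigma]$,
compatibly with the action of $\Sigma$.
\item[(b)] The complex $\cK(S)\otimes^L_{\ZZ_p[u]}\FF_p(u)$ has cohomology only in
degrees $2$ and $3$.
\end{itemize}
\end{lem}

\begin{proof}
The fibre of $\can-\Fr_1$ computes the flat cohomology of $\ZZ_p(1)$, by
\cite[Proposition~8.4]{BMS} and \cite[II.5]{Il}. Passing to $S^{(\ell)}$ tensors
both complexes with $W(\FF_{p^\ell})$ and tensors $\Fr_1$ with the Frobenius of
that ring. Since $W(\FF_{p^\ell})$ is free of rank one over $\ZZ_p[\Sigma]$, we
obtain (a).

If the cohomology in (b) is non-zero in degree $i$, then (a) gives
$\dim H^i(S^{(\ell)},\mu_p)\ge\ell$ for all $\ell$. But this group vanishes for
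$i\le0$. For $i=1$ it equals $\Pic(S^{(\ell)})[p]$, whose order is bounded
independently of $\ell$. Finally $H^i(S^{(\ell)},\mu_p)$ is dual to
$H^{5-i}(S^{(\ell)},\mu_p)$ by \cite[Theorem~1.9]{Mi2}.
\end{proof}

Now let $X\to C$, $\rho$ and $R$ be as in the previous section, subject to $(*)$,
and put $S:=\cE\times_CX$. This surface is smooth, because at every point of $C$
one of the two morphisms $\cE\to C$ and $X\to C$ is smooth. The same holds for
$S':=S/\Gamma=\cE\times_C(X/\Gamma)$, and $\Gamma$ acts freely on $S$. The group
$G$ acts on $\cK(S)$, and we put
\[\cK_\rho:=\cK(S)\otimes^L_{\ZZ_p[G][u],\,\rho}R.\]
Of the two mutually inverse actions of $G$ on cohomology, we use the one for which
the trace formula produces $\rho$ rather than $\rho^{-1}$.

\begin{thm}\label{EulerFormula}
The complex $\cK_\rho$ is represented by a map $R^r\to R^r$, placed in degrees $2$
and $3$, whose determinant is a unit multiple of
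\[q^{\deg\omega}\,\frac{L(E,\rho,T/q)}{L(\rho,T/q)}.\]
In particular, this element of $R[1/p]$ belongs to $R$.
\end{thm}

\begin{proof}
We compute cohomology with the alternating \v Cech complexes of a finite cover of
$S$ by $G$-stable affine open sets. Let $U$ be an intersection of such sets. As
$\Gamma$ acts freely, $\cO(U)$ contains an element of $\Gamma$-trace $1$. The
trace of its Teichm\"uller lift is a unit, and $|G'|$ is prime to $p$. Hence
$W\cO(U)$ contains an element of $G$-trace $1$. It follows that each module $Y$
among $W\Omega^j(U)$ and $VW\cO(U)$ is a direct summand of
$\ZZ_p[G]\otimes_{\ZZ_p}Y$. So $Y$ has projective dimension at most one over
$\ZZ_p[G]$, and the norm identifies its derived $\Gamma$-coinvariants with
$Y^\Gamma$. By \'etale descent, $Y^\Gamma$ is the corresponding module for
$U/\Gamma$.

Thus $R\Gamma(S,\cN)$ and $R\Gamma(S,W\Omega^\bullet)$ are perfect over
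$\ZZ_p[G]$, and the derived $\Gamma$-coinvariants of $\cK(S)$ are $\cK(S')$. In the
same way, $R\Gamma(S,\cO_S)$ is perfect over $\FF_p[G]$, with coinvariants
$R\Gamma(S',\cO_{S'})$.

The reduction of $\cK_\rho$ to the residue field of $R$ is therefore a direct
summand of $\cK(S')\otimes^L\FF(u)$. By Lemma~\ref{special}(b), a minimal free
complex representing $\cK_\rho$ has terms only in degrees $2$ and $3$. After
inverting $p$, the map $\can$ is a quasi-isomorphism and
$\can-u\Fr_1=(1-u\Fr/p)\circ\can$. So $\cK_\rho[1/p]$ is acyclic and the two terms
have the same rank.

For a perfect complex $Y$ over $R$ with $Y[1/p]$ acyclic, let
$\Div(Y)\in R[1/p]^\times/R^\times$ be its divisor in the sense of \cite{KnM}. It
is multiplicative in exact triangles. We normalise it so that a map $d$ of free
modules in degrees $i-1$ and $i$ has divisor $(\det d)^{(-1)^i}$. The determinant
we seek is $\Div(\cK_\rho[1])$. Comparing the cones of $\can-u\Fr_1$ and of $\can$,
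we get
\begin{equation}\label{divisor}
\Div(\cK_\rho[1])=\Div\bigl(R\Gamma(S,\cO_S)\otimes^L_\rho R\bigr)\cdot
\prod_i\det\bigl(1-u\Fr/p\mid H^i_\rho\bigr)^{(-1)^i},
\end{equation}
where $H^i_\rho:=H^i(S,W\Omega^\bullet)\otimes_\rho R[1/p]$.

Since $R\Gamma(S,\cO_S)$ is perfect over $\FF_p[G]$, the first factor in
(\ref{divisor}) is $p^e$, where $e$ is the Euler characteristic over $\FF$ of the
$\rho$-part of $R\Gamma(S',\cO_{S'})\otimes_{\FF_p}\FF$. The $\rho$-part of the
direct image of $\cO_{X/\Gamma}\otimes_{\FF_p}\FF$ is a line bundle $\mathcal M$
on $C\otimes_{\FF_p}\FF$. By flat base change and Riemann--Roch,
\[e=\chi(\mathcal M)-\chi(\mathcal M\otimes\omega^{-1})=f\deg\omega.\]

For $\gamma\in G$ and $n\ge1$, the map $\gamma\Fr^n$ is the Frobenius of a twisted
form of $S$ over $\FF_{p^n}$. So the trace formula \cite{KM} applies to it. It
shows that the second factor in (\ref{divisor}) is $Z(T/q)^{-1}$, where $Z(T)$ is
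the Artin L-function of $\rho$ for the cover $S\to\cE$.

We compute $Z$ fibre by fibre. Let $x$ be a place of $C$ and let $P_x$ be the
Euler polynomial of $E$ at $x$. By Kodaira's classification, the fibre $\cE_x$ has
zeta function
\[\frac{P_x(y)}{(1-y)(1-|x|y)\,B_x(|x|y)}.\]
Here $B_x\in1+y\ZZ[y]$ accounts for the components that miss the zero section, and
$B_x=1$ if $x\nmid N$. The factor of $Z$ at $x$ is obtained by substituting
$y=\rho(x)T^{\deg x}$ if $\rho$ is unramified at $x$, and it is $1$ otherwise.
Hence
\[Z(T/q)^{-1}=\frac{L(E,\rho,T/q)}{L(\rho,T/q)}\cdot
\frac{\prod_{x\mid N}B_x(\rho(x)T^{\deg x})}{L(\rho,T)}.\]
The last fraction is a unit in $R$ by (\ref{unit}), and the theorem follows.
\end{proof}

Let us take $X=C$ and $\cO=\ZZ_p$. Then $R$ is the discrete valuation ring
$\ZZ_p[u]_{(p)}$, and
\begin{equation}\label{Smith}
\cK(\cE)\otimes^L R\;\cong\;\bigoplus_{i=1}^r\bigl(R\xrightarrow{\;p^{k_i}\;}R\bigr)
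\qquad\text{with all }k_i\ge1,
\end{equation}
in degrees $2$ and $3$. We put $r(E/K):=r$ and $\mu(E/K):=k_1+\dots+k_r$. We call
a prime $\ell\nmid pf$ \emph{harmless} for $E/K$ if every irreducible component of
every singular fibre of $\cE$ stays irreducible over $\FF_{q^\ell}$. All but
finitely many primes are harmless.

\begin{prop}\label{invariants}
\begin{itemize}
\item[(a)] We have $\mu(E/K)=v(L(E,T/q))+f\,h(E)$.
\item[(b)] For all sufficiently large primes $\ell$ we have
\[\Sha(E/K^{(\ell)})[p^\infty]^\new\cong\bigoplus_{i=1}^rA_\ell/p^{k_i}
\quad\text{and}\quad\Sel_p(E/K^{(\ell)})^\new\cong(A_\ell/p)^r.\]
\item[(c)] For every harmless prime $\ell$ we have
$(\ell-1)\,r\le\dim_{\FF_p}\Sel_p(E/K^{(\ell)})^\new$.
\end{itemize}
\end{prop}

\begin{proof}
By the functional equation, the zeta function of $C$ evaluated at $T/q$ has
valuation $f(1-g)$. So (a) follows from Theorem~\ref{EulerFormula}.

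The isomorphism (\ref{Smith}) is defined over $\ZZ_p[u][1/s]$ for some polynomial
$s$ not divisible by $p$. For large $\ell$ the element $s$ is a unit in $A_\ell$.
Lemma~\ref{special}(a) then gives
\[H^2(\cE^{(\ell)},\ZZ_p(1))^\new=0,\qquad
H^2(\cE^{(\ell)},\mu_{p^k})^\new\cong\bigoplus_iA_\ell/p^{k_i}\quad(k\ge\max k_i).\]
By the Kummer sequence, the first equality implies
$(\Pic(\cE^{(\ell)})\otimes\ZZ_p)^\new=0$. The second group is therefore
$\Br(\cE^{(\ell)})[p^k]^\new$. Now $\Br(\cE^{(\ell)})=\Sha(E/K^{(\ell)})$ by
\cite[\S4]{Gr}, and $E(K^{(\ell)})$ is a quotient of $\Pic(\cE^{(\ell)})$. This
proves (b).

For (c), let $Y^i$ be the cohomology modules of $\cK(\cE)\otimes^L\FF_p[u]$. Then
$Y^1$ is torsion and $Y^2$ has rank $r$. Write $d_i$ for the dimension of
$H^i(\cE^{(\ell)},\mu_p)^\new$, so that
\[d_i=\dim Y^i/\Phi_\ell Y^i+\dim Y^{i+1}[\Phi_\ell].\]
From $d_0=0$ we get $Y^1[\Phi_\ell]=0$, and hence $Y^1/\Phi_\ell Y^1=0$. Therefore
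\[d_2-d_1\ge\dim Y^2/\Phi_\ell Y^2-\dim Y^2[\Phi_\ell]=(\ell-1)r.\]
On the other hand, the Kummer sequence gives
\[d_2-d_1=\operatorname{rank}\,(\Pic(\cE^{(\ell)})\otimes\ZZ_p)^\new
+\dim\Sha(E/K^{(\ell)})[p]^\new.\]
The kernel of $\Pic(\cE^{(\ell)})_\QQ\to E(K^{(\ell)})_\QQ$ is spanned by the zero
section, the class of a fibre and the components of the singular fibres. As $\ell$
is harmless, $\Sigma$ fixes this kernel. So the rank above is at most
$\dim(E(K^{(\ell)})/p)^\new$, and (c) follows.
\end{proof}

\section{Computing Selmer Groups}\label{SelmerSection}

Throughout this section $E$ is Frobenius-minimal and $r:=r(E/K)$. We prove the
following theorem.

\begin{thm}\label{tower}
There is a tower $K=F_0\subset F_1\subset F_2\subset\cdots$, with $F_n/K$ cyclic of
degree $p^n$, such that:
\begin{itemize}
\item[(a)] every $F_n/K$ is unramified at the places dividing $N$ and totally
ramified at some place;
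\item[(b)] $r(E/F_n)\le r$ for all $n$.
\end{itemize}
\end{thm}

We start with the structure of $E[p]$. Since $E$ is non-isotrivial, it is
ordinary. Let $Q$ be the \'etale quotient of $E[p]$. The Weil pairing identifies
the connected part with the Cartier dual of $Q$. Let $I/K$ be the splitting field
of $Q$, which is cyclic of degree dividing $p-1$. After trivialising $Q$ over $I$,
we have an extension
\begin{equation}\label{extension}
0\to\mu_p\to E[p]\to\ZZ/p\to0.
\end{equation}
Let $z\in I^\times$ represent its class in $H^1(I,\mu_p)=I^\times/I^{\times p}$.

The curve $E$ has no point of order $p$ over $K^{\mathrm{sep}}$. Indeed, the
quotient by such a point would be an \'etale isogeny of degree $p$ with inseparable
dual, and this would force $j(E)\in K\cap(K^{\mathrm{sep}})^p=K^p$. In particular
(\ref{extension}) does not split, so $dz\ne0$.

For $c\in H^1(\,\cdot\,,E[p])$ we write $\bar c$ for its image in
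$H^1(\,\cdot\,,Q)$. A local class is called \emph{Kummer} if it comes from a local
point of $E$. Under the cup product defined by the Weil pairing, any two Kummer
classes pair to zero, see \cite[\S4]{PR}.

\begin{lem}\label{local}
Let $k$ be a completion of a finite separable extension of $I$. Assume that the
place lies over a place of good ordinary reduction and that $z$ is a unit in $k$.
Let $c,c'\in H^1(k,E[p])$.
\begin{itemize}
\item[(a)] We have $\bar c\cup z=0$ in $\Br(k)$.
\item[(b)] If $c'$ is Kummer, then $\bar c'$ is unramified. We put
$\red(c'):=\bar c'(\mathrm{Frob})$.
\item[(c)] If $\bar c=0$, then $c$ comes from some $y\in k^\times$, and
$\val(c):=\ord(y)\bmod p$ depends only on $c$. The class $c$ is Kummer if and only
if $\val(c)=0$.
\item[(d)] If $\bar c=0$ and $c'$ is Kummer, then
$\inv(c\cup c')=\pm\frac1p\val(c)\red(c')$, with a universal sign.
\end{itemize}
\end{lem}

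\begin{proof}
The sequence (\ref{extension}) yields the exact sequence
\[\ZZ/p\to k^\times/k^{\times p}\to H^1(k,E[p])\to H^1(k,\ZZ/p)\to\Br(k).\]
Up to sign, the first map sends $1$ to $z$ and the last is the cup product with
$z$. This gives (a) and the first part of (c).

By Lang's theorem, the Kummer classes are those that come from the $p$-torsion of
the smooth model over $\cO_k$. The sequence (\ref{extension}) extends to $\cO_k$,
and $H^1(\cO_k,\ZZ/p)$ is the group of unramified characters. This gives (b) and
the rest of (c). Finally $c\cup c'=\pm\,y\cup\bar c'$, and (d) is the formula for
the invariant of an unramified cyclic algebra.
\end{proof}

Without a trivialisation of $Q$, we have $\red(c')\in Q(k)$ and
$\val(c)\in\Hom(Q(k),\ZZ/p)$.

\begin{lem}\label{injective}
For all sufficiently large primes $\ell$, the map $c\mapsto\bar c$ from
$\Sel_p(E/K^{(\ell)})^\new$ to $H^1(IK^{(\ell)},\ZZ/p)$ is injective.
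\end{lem}

\begin{proof}
Restriction to $IK^{(\ell)}$ is injective, since the degree is prime to $p$. By
Lemma~\ref{local}(c), a class in the kernel comes from an element
$y\in(IK^{(\ell)})^\times$ whose order is divisible by $p$ at all places outside a
fixed finite set of places of $I$. Let $t$ be the number of geometric points in
that set and let $g_I$ be the genus of $I$. Modulo $p$th powers there are at most
$p^{t+g_I}$ such elements. This bound does not depend on $\ell$, whereas a non-zero
$A_\ell/p$-module has more than $\ell$ elements.
\end{proof}

We now make three choices.

\smallskip
\emph{The prime $\ell$.} We fix a harmless prime $\ell>p$ to which
Proposition~\ref{invariants}(b) and Lemma~\ref{injective} apply. We also require
that, for every $x\mid N$, it divides neither $\deg x$ nor the order of the
automorphism group of the geometric component group $\Pi_x$ of the N\'eron model.
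We put $K':=K^{(\ell)}$ and $\mathcal S:=\Sel_p(E/K')^\new\cong(A_\ell/p)^r$.

\smallskip
\emph{The places $x_0,\dots,x_r$.} We call a place of $K$ \emph{admissible} if $E$
has good ordinary reduction there, if it splits completely in $I$, and if neither
$z$ nor $dz/z$ has a zero or a pole above it. As $dz\ne0$, almost all places that
split completely in $I$ are admissible.

Let $\lambda_1,\dots,\lambda_r$ generate $\Hom(\mathcal S,\ZZ/p)$ over
$\FF_p[\Sigma]$. By Lemma~\ref{injective}, each $\lambda_i$ is of the form
$c\mapsto\bar c(\sigma_i)$ with $\sigma_i$ in the absolute Galois group of $IK'$.
By Chebotarev's theorem there are distinct admissible places $x_1,\dots,x_r$, split
completely in $IK'$, such that $\lambda_i$ is given by $\red$ at a place above
$x_i$. Let $\mathcal W$ be the set of the $\ell r$ places of $K'$ above
$x_1,\dots,x_r$. The map
\begin{equation}\label{red}
\red:\ \mathcal S\longrightarrow\Bigl(\bigoplus_{w\in\mathcal W}Q(K'_w)\Bigr)^\new
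\end{equation}
is $\Sigma$-equivariant, and its kernel is killed by every $\lambda_i$. So it is
injective. Both sides have dimension $(\ell-1)r$, so it is bijective.

Since $I/K$ and $K'/K$ have coprime degrees, there is also an admissible place
$x_0$ that is inert in $K'$. We fix one.

\smallskip
\emph{The tower.} For $1\le i\le r$ we fix an embedding of $I$ into $K_{x_i}$. By
Riemann--Roch there is a function $b\in K$, regular outside $x_0,\dots,x_r$, which
has a pole of order prime to $p$ at $x_0$ and simple poles at $x_1,\dots,x_r$ with
\[\Tr\Res_{x_i}\Bigl(b\,\frac{dz}{z}\Bigr)\ne0\qquad(1\le i\le r).\]
Here $\Tr$ is the trace from the residue field to $\FF_p$. Let $F_n/K$ be the
Artin--Schreier--Witt extension defined by the Witt vector $(b,0,\dots,0)$ of
length $n$. It is cyclic of degree $p^n$, totally ramified at $x_0,\dots,x_r$ and
unramified elsewhere. Let $\psi$ be the Artin--Schreier character of $b$. By
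Schmid's formula \cite[XIV, \S5]{Se},
\begin{equation}\label{Schmid}
\psi\cup z\ne0\quad\text{in }\Br(K_{x_i})\qquad(1\le i\le r).
\end{equation}

We put $F_n':=F_n^{(\ell)}$ and $\Gamma_n:=\Gal(F_n'/K')$, so that
$\Gal(F_n'/K)=\Gamma_n\times\Sigma$. The places in $\mathcal W$ are totally
ramified in $F_n'$. Hence $\red$ is also defined on $\Sel_p(E/F_n')^\new$, with the
same target as in (\ref{red}).

\begin{prop}\label{control}
For every $n\ge1$, the map $\red$ is injective on $\Sel_p(E/F_n')^\new$.
\end{prop}

\begin{proof}
The kernel is a module over $\FF_p[\Gamma_n]$ and $\Gamma_n$ is a $p$-group. So it
suffices to show that a $\Gamma_n$-invariant element of the kernel is zero. As
$E[p](F_n')=0$, such an element is the restriction of a unique class
$c\in H^1(K',E[p])^\new$. We examine $c$ at each place $w$ of $K'$.

Suppose first that $w$ does not lie over any of $x_0,\dots,x_r$, and let $x$ be the
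place of $K$ below it. The image of $c$ in $H^1(K'_w,E)$ is killed by an unramified
extension. By \cite[I.3.8]{Mi3} it lies in the first cohomology group of the
residue field of $w$ with values in $\Pi_x$. This group is zero if $x\nmid N$. If
$x\mid N$, then $w$ is the only place above $x$. The Frobenius $\phi$ of $x$ acts
on $\Pi_x$ with order prime to $\ell$, so the group is
$\Pi_x/(\phi^\ell-1)=\Pi_x/(\phi-1)$, on which $\Sigma$ acts trivially. Since $c$
is new, its image is zero. Thus $c$ is Kummer at $w$.

Now let $w$ be the place above $x_0$. By Lemma~\ref{local}(b), the character
$\bar c$ becomes unramified over $F'_{n,w}$. So it is killed by the maximal
unramified extension of $F'_{n,w}$, which is abelian over $K_{x_0}$. As $Q$ is
constant over $K_{x_0}$, it follows that $\bar c$ is $\Sigma$-invariant at $w$.
Being new, it is zero. The element $\val(c)$ is likewise both new and
$\Sigma$-invariant, hence zero. Thus $c$ is Kummer at $w$.

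Finally let $w\in\mathcal W$. Over $F'_{n,w}$ the character $\bar c$ is unramified
and vanishes on Frobenius, so it is zero. The extension $F'_{n,w}/K'_w$ is cyclic
of degree $p^n$, so $\bar c$ is a multiple of $\psi$ at $w$. Lemma~\ref{local}(a)
and (\ref{Schmid}) show that this multiple is zero. Hence $\val_w(c)$ is defined.
The vector $(\val_w(c))_{w\in\mathcal W}$ is new, because $c$ is.

For every $c'\in\mathcal S$, the local invariants of $c\cup c'\in\Br(K')$ add up to
zero. They vanish outside $\mathcal W$, where both classes are Kummer. By
Lemma~\ref{local}(d) we obtain
\[\sum_{w\in\mathcal W}\val_w(c)\red_w(c')=0\qquad\text{for all }c'\in\mathcal S.\]
As (\ref{red}) is surjective, $\val_w(c)=0$ for all $w\in\mathcal W$. So $c$ is
Kummer everywhere, that is, $c\in\mathcal S$. We have seen that $\red(c)=0$, and
(\ref{red}) is injective. Hence $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tower}]
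Part (a) holds by construction. It implies that $F_n$ has constant field $\FF_q$
and that the minimal regular model of $E/F_n$ is the base change of $\cE$. This
model is a Galois cover of $\cE$ of degree $p^n$. The constant field of a component
of a singular fibre therefore has $p$-power degree over that of its image, so
$\ell$ is harmless for $E/F_n$. Propositions~\ref{invariants}(c) and~\ref{control}
now give
\[(\ell-1)\,r(E/F_n)\le\dim\Sel_p(E/F_n')^\new\le(\ell-1)\,r.\qedhere\]
\end{proof}

\section{The Main Theorem}\label{MainSection}

We now combine the previous sections. The curve $E$ is again an arbitrary
non-isotrivial elliptic curve over $K$.

\begin{thm}\label{main}
We have $m(E)\le f\,h(E)$, with equality if $E$ is Frobenius-minimal.
\end{thm}

\begin{proof}
\emph{The upper bound.} By Lemma~\ref{values} we have to show that
$v(\varphi(\cL,\xi))\ge-f\,h(E)$ for all $\cL$ and $\xi$. We may assume that
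$n:=\deg\cL\ge0$. Choose a place $P\nmid N$ with $\deg P>n+1$. Then $H^0(C,\cL)$
embeds into $\cL|_P$ as a proper subspace, so $\xi$ extends to a non-zero
functional on $\cL|_P$. Thus $\xi=\lambda\circ t$ for some trivialisation $t$,
where $\lambda$ is the trace. No non-zero section of $\cL$ vanishes at $P$. By
(\ref{Birch}), $\varphi(\cL,\xi)$ is therefore a coefficient of
\[\theta:=\tau\cdot\sum_{D\ge0,\ \deg D=n}a(D)\,q^{-n}\,[D]\,c_1^{-n}
\;\in\;\QQ(\zeta_p)[G],\]
where $G=G'\times\Gamma$ is the group of the cover $X_P\to C$.

Let $\cO$ contain the roots of unity of order $p\,|G'|$, and let $\rho$ be a
character of $G'$. Theorem~\ref{EulerFormula} and Proposition~\ref{rankone} give
\[\rho(\tau)L(E,\rho,T/q)=\frac{L(E,\rho,T/q)}{L(\rho,T/q)}\cdot\rho(\tau)L(\rho,T/q)
\in q^{-\deg\omega}\,q^{1-g}R=q^{-h(E)}R.\]
The left-hand side is a polynomial, so by (\ref{Gauss}) its coefficients lie in
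$q^{-h(E)}\cO[\Gamma]$. Since $n<\deg P$, its coefficient of $T^n$ is
$\rho(\theta)$, whether or not $\rho$ is ramified. As
$\cO[G]=\prod_\rho\cO[\Gamma]$, we conclude that $\theta\in q^{-h(E)}\cO[G]$.

\smallskip
\emph{The lower bound.} Let $E$ be Frobenius-minimal, let $(F_n)$ be the tower of
Theorem~\ref{tower}, and put $\mu_n:=\mu(E/F_n)$. We fix $n\ge1$ such that
$d:=p^{n-1}(p-1)$ is larger than $r=r(E/K)$. We first show that
\begin{equation}\label{growth}
\mu_n-\mu_{n-1}\le r.
\end{equation}
Choose a new prime $\ell'$, so large that Proposition~\ref{invariants}(b) applies
to $E/F_n$ and to $E/F_{n-1}$. Let $A$ be one of the discrete valuation rings of
which $A_{\ell'}$ is the product. For $i=n-1,n$, let $Y_i$ be the $A$-component of
$\Sha(E/F_i^{(\ell')})[p^\infty]$. Then $Y_i$ has length $\mu_i$ over $A$. By
Theorem~\ref{tower}(b), $Y_n/pY_n$ has length at most $r$.

Let $\nu\in\ZZ[\Gal(F_n/K)]$ be the sum of the elements of the subgroup of order
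$p$. It acts on $Y_n$ as corestriction to $Y_{n-1}$ followed by restriction, so
$\nu Y_n$ has length at most $\mu_{n-1}$. The quotient $Y_n/\nu Y_n$ is a finite
module over $A[\Gal(F_n/K)]/(\nu)\cong A[\zeta_{p^n}]$, a discrete valuation ring
that is totally ramified of degree $d$ over $A$. A cyclic summand that is not
killed by $p$ would have length $d>r$ modulo $p$. Hence $Y_n/\nu Y_n$ is killed by
$p$ and has length at most $r$. This proves (\ref{growth}).

Let $\chi$ run through the $d$ faithful characters of $\Gal(F_n/K)$, and let
$M_\chi$ be the conductor of $\chi$. We have
\[L(E/F_n,T)=L(E/F_{n-1},T)\prod_\chi L(E,\chi,T).\]
The Hodge bundle of $E/F_i$ has degree $p^i\deg\omega$. With the
conductor-discriminant formula for the genus, this gives
\[h(E/F_n)-h(E/F_{n-1})=\sum_\chi\bigl(h(E)+\tfrac12\deg M_\chi\bigr).\]
By Theorem~\ref{tower}(a), each $M_\chi$ is non-zero and disjoint from $N$.
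Propositions~\ref{invariants}(a) and~\ref{wild} therefore yield
\[\mu_n-\mu_{n-1}=\sum_\chi\Bigl(v\bigl(L(E,\chi,T/q)\bigr)+\tfrac12f\deg M_\chi
+f\,h(E)\Bigr)\ge d\,\bigl(f\,h(E)-m(E)\bigr).\]
Together with (\ref{growth}), this shows that $f\,h(E)-m(E)\le r/d<1$. The
left-hand side is an integer, so $m(E)\ge f\,h(E)$.
\end{proof}

\begin{cor}\label{formula}
The isogeny class of $E$ contains a Frobenius-minimal curve $E_0$. For any such
curve, the values of $\varphi$ generate $q^{-h(E_0)}\ZZ$, and $h(E_0)$ is the
minimum of $h$ on the class.
\end{cor}

\begin{proof}
Suppose that $j(E)=j_1^p$ with $j_1\in K$, and let $E_1/K$ have invariant $j_1$.
Since $j(E)$ is not constant, $E$ is a quadratic twist of $E_1^{(p)}$. After
twisting $E_1$ by the same character, we have $E\cong E_1^{(p)}$, which is isogenous
to $E_1$. Repeating this finitely many times produces $E_0$. The other claims
follow from Theorem~\ref{main}, because $\varphi$ depends only on the isogeny
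class.
\end{proof}

\section{The Degree of the Modular Parametrisation}\label{DegreeSection}

In this section $E$ has split multiplicative reduction at a place $\infty$, and
$N=\fn\infty$. We put $h:=h(E_0)$, with $E_0$ as in Corollary~\ref{formula}. Implied
constants depend only on $K$ and $\infty$. With the Manin constant known, the
degree formula follows by the method of Gekeler \cite{Ge} and Papikian \cite{Pp}.

We recall the facts that we need from \cite{GR}. Let $\mathcal T$ be the
Bruhat--Tits tree of $\GL_2(K_\infty)$. Over $K_\infty$, the curve $X_0(\fn)$ is a
finite disjoint union of Mumford curves attached to arithmetic groups
$G_i\subset\GL_2(K)$. The oriented edges of the graphs $G_i\backslash\mathcal T$
form the set $\GL_2(K)\backslash\GL_2(\Ad_K)/K_\infty^\times K_0(N)$, and $\varphi$
is a harmonic cochain with finite support on it. For an edge $\epsilon$, let
$n(\epsilon)$ be the order of its stabiliser in $G_i/\FF_q^\times$. The Petersson
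product is
\[\langle\alpha,\beta\rangle=\sum_\epsilon n(\epsilon)^{-1}\alpha(\epsilon)\beta(\epsilon),\]
summed over the unoriented edges of these graphs. Multiplication by $n(\epsilon)$
identifies $\bigoplus_iH_1(G_i\backslash\mathcal T,\ZZ)$ with the lattice $H$ of
finitely supported harmonic cochains $\alpha$ such that
$n(\epsilon)\mid\alpha(\epsilon)$ for all $\epsilon$.

The Jacobian $J$ of $X_0(\fn)$ is the quotient of the split torus
$\mathbb T=\Hom(H,\mathbb G_m)$ by $H$. The embedding of $H$ comes from a period
pairing $H\times H\to K_\infty^\times$ whose valuation is the Petersson product, and
the uniformisation is compatible with the Hecke operators. The strong Weil curve
$E^{\mathrm{opt}}$ is the quotient of $J$ by an abelian subvariety that is isogenous
to $E$. The dual of the projection $\pi_*:J\to E^{\mathrm{opt}}$ is a closed
immersion $\pi^*$, and $\pi_*\pi^*$ is multiplication by $\delta$. (The degree
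$\delta$ is summed over the geometric components of $X_0(\fn)$.)

\begin{prop}\label{degree}
There is a positive divisor $t$ of $(|\infty|-1)(q^2-1)^2$ such that
\[\delta\cdot\bigl(-\ord_\infty j(E^{\mathrm{opt}})\bigr)
=t^2\,q^{2h}\,\langle\varphi,\varphi\rangle.\]
\end{prop}

\begin{proof}
The map $\pi^*$ lifts to an isomorphism from $\mathbb G_m$ onto a subtorus
$\mathbb T'\subset\mathbb T$. It sends the Tate period of $E^{\mathrm{opt}}$ to a
generator $\gamma$ of $H\cap\mathbb T'$. Dually, $\pi_*$ lifts to the character
$\gamma$ of $\mathbb T$. Evaluating $\pi_*\pi^*$ on the Tate period and taking
valuations, we find that the left-hand side equals $\langle\gamma,\gamma\rangle$.

By multiplicity one, $\gamma$ is a rational multiple of $\varphi$. Let $\gamma_0$
generate $H\cap\QQ\varphi$. The image of $\gamma_0$ in
$(\mathbb T/\mathbb T')(K_\infty)$ is torsion, so it is killed by $|\infty|-1$.
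Hence $\gamma=t_1\gamma_0$ with $t_1\mid|\infty|-1$.

By Corollary~\ref{formula}, $\alpha:=q^h\varphi$ is a primitive integer-valued
cochain. It remains to show that $(q^2-1)^2\alpha\in H$; for then
$\gamma_0=t_2\alpha$ with $t_2\mid(q^2-1)^2$.

The stabiliser in $G_i$ of an edge $\epsilon$ of $\mathcal T$ is a finite subgroup
of an Iwahori group, and the eigenvalues of its elements lie in $\FF_{q^2}$. So the
prime-to-$p$ part of its order divides $(q^2-1)^2$. Suppose that its Sylow
$p$-subgroup $U$ is non-trivial. Then $U$ fixes one point of $\PP^1(K_\infty)$ and
acts freely on the complement. The edge $\epsilon$ divides $\PP^1(K_\infty)$ into two
$U$-stable compact open sets, and $U$ acts freely on one of them. This set has a
compact open fundamental domain. The cochain $\alpha$ defines a $U$-invariant
integer-valued measure that gives the set the mass $\pm\alpha(\epsilon)$. Hence
$|U|$ divides $\alpha(\epsilon)$, as required.
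\end{proof}

\begin{lem}\label{Petersson}
We have $\langle\varphi,\varphi\rangle=|N|\,(\log(2+\deg N))^{O(1)}$.
\end{lem}

\begin{proof}
We integrate $\varphi^2$ against the Eisenstein series whose defining section is
supported on $B(\Ad_K)K_0(N)$ and equals $|y|^s$ on the matrices in
(\ref{Fourier}). Its residue at $s=1$ is a constant, inversely proportional to the
index of $K_0(N)$ in the maximal compact subgroup. Unfolding gives the
Rankin--Selberg formula
\[\langle\varphi,\varphi\rangle=c\;|N|\prod_{x\mid N}\bigl(1+|x|^{-1}\bigr)\cdot
\Res_{s=1}\sum_{D\ge0}a(D)^2|D|^{-1-s},\]
where $c>0$ depends only on $K$ and $\infty$.

Outside $N$, the series has the same Euler factors as
$\zeta_K(s)\zeta_K(2s)^{-1}L(\mathrm{Sym}^2E,q^{-1-s})$. At $x\mid N$, the logarithms
of the two Euler factors at $s=1$ are $O(|x|^{-1})$. Moreover
$\sum_{x\mid N}|x|^{-1}=O(\log\log(2+\deg N))$. So it suffices to show that
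$\log L(\mathrm{Sym}^2E,q^{-2})=O(\log\log(2+\deg N))$.

As $E$ is non-isotrivial, $\mathrm{Sym}^2E$ is geometrically irreducible. Each of
its ramification breaks is at most the largest break of $E$ at the same place. By
the Grothendieck--Ogg--Shafarevich formula and \cite[3.2.3]{De2}, its L-function is
therefore a polynomial of degree $O(\deg N)$ whose inverse roots have absolute
value $q^{3/2}$. Write its logarithm as $\sum_nb_nT^n/n$. The Euler product gives
$b_n=O(q^{2n})$, and the roots give $b_n=O(q^{3n/2}\deg N)$. We use the first
estimate for $n\le2\log_q(2+\deg N)$ and the second for larger $n$.
\end{proof}

\begin{thm}\label{degreeformula}
We have
\[\delta\cdot\bigl(-\ord_\infty j(E^{\mathrm{opt}})\bigr)
=|N|\,|\Delta_{E_0}|^{1/6}\,(\log(2+\deg N))^{O(1)},\]
and $\delta\le|N|^2(\log(2+\deg N))^{O(1)}$.
\end{thm}

\begin{proof}
Since $q^{2h}=q^{2g-2}|\Delta_{E_0}|^{1/6}$, the first claim follows from
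Proposition~\ref{degree} and Lemma~\ref{Petersson}. As $j(E_0)$ is not a $p$th
power, the inequality of Pesenti and Szpiro \cite{PS} reads
$\deg\Delta_{E_0}\le6(\deg N+2g-2)$. Together with
$-\ord_\infty j(E^{\mathrm{opt}})\ge1$, this gives the second claim.
\end{proof}

Our proof uses the elliptic surface $\cE$ throughout, and it leaves the following
question open.

\begin{problem}\upshape
Determine the fractional ideal generated by the values of an arbitrary normalised
cuspidal newform on $\GL_n(\Ad_K)$, at a prime above $p$, in terms of lattices in
the associated $F$-isocrystal.
\end{problem}

\end{document}
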